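\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\bar u}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\Au}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{center}
\textbf{\large WEAK KAM THEORY FOR HAMILTON-JACOBI EQUATIONS IN PERIODIC MEDIA: THE TWO-SCALE EXPANSION OF THE SOLUTION SEMIGROUP}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\small {\sc Abstract.} This paper concerns the Cauchy problem
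\[
\begin{cases}
\partial_tu^\e+H(x/\e,\kappa u^\e,\partial_xu^\e)=0,\\
u^\e(x,0)=g(x)+\e\psi(x/\e),
\end{cases}
\]
where $H$ is a periodic Tonelli Hamiltonian which may depend on the unknown function. We give a rigorous form to the two-scale expansion
\[
u^\e=\bu+\e v(x/\e)+o(\e)
\]
of Lions, Papanicolaou and Varadhan. For $\kappa=1$, every microscopic profile at a differentiability point of $\bu$ is a weak KAM solution of the cell problem. For $\kappa=\e$, and in particular for $H$ independent of $u$, we determine $v$ completely, including its additive constant. It is the value of an optimal switching problem among Mather measures. The expansion holds at every point, shocks included, in dimension at most three for smooth $H$ and in all dimensions for generic $H$. For an arbitrary $H$ it holds almost everywhere, for almost every tilt of $C^{1,1}$ data.
\end{quote}

\tableofcontents

\section{\sc Introduction and main results}

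Let $\T^n=\R^n/\Z^n$ and let $H=H(X,u,p)$ be a $C^2$ Hamiltonian on $\T^n\times\R\times\R^n$. Functions on $\T^n$ are regarded as periodic functions on $\R^n$. For $0<\e\le1$ and $0\le\kappa\le1$, we study the viscosity solution $u^\e$ of
\begin{equation}\label{hj}
\begin{cases}
\partial_tu^\e+H(x/\e,\kappa u^\e,\partial_xu^\e)=0,& (x,t)\in\R^n\times(0,\infty),\\
u^\e(x,0)=g(x)+\e\psi(x/\e).
\end{cases}
\end{equation}
In the variables $X=x/\e$, $\tau=t/\e$, the function $U=u^\e/\e$ satisfies
\begin{equation}\label{micro}
\partial_\tau U+H(X,\kappa\e U,\partial_XU)=0,\qquad U(X,0)=\e^{-1}g(\e X)+\psi(X).
\end{equation}
To compute $u^\e(x,t)$ with an error $o(\e)$ is therefore to compute the solution semigroup of (\ref{micro}) at the large time $t/\e$ with an error $o(1)$.

On a compact manifold, the large time behavior of the semigroup is described by weak KAM theory. In 1998, A. Fathi \cite{F98} proved that the Lax-Oleinik semigroup of an autonomous Tonelli Lagrangian converges (see \cite{CZ} for recent work on the rate). X. Su, L. Wang and J. Yan \cite{SWY} extended this theorem to Hamiltonians which are non-decreasing in $u$, by means of an implicit variational principle. The principle does not require monotonicity (see \cite{WWY}). These convergence theorems do not apply to (\ref{micro}) with a general $g$, because the slope of the datum, which plays the role of the cohomology class, varies from place to place.

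For general $g$ the question belongs to homogenization theory. P.-L. Lions, G. Papanicolaou and S. R. S. Varadhan \cite{LPV} started from the ansatz
\begin{equation}\label{ansatz}
u^\e(x,t)\approx\bu(x,t)+\e\,v\big(x/\e,\partial_x\bu(x,t)\big),
\end{equation}
where the corrector $v$ is a periodic solution of the cell problem
\begin{equation}\label{cell}
H(X,r,c+\partial_Xv)=\bar H(r,c),\qquad X\in\T^n.
\end{equation}
The leading term of (\ref{ansatz}) was justified in \cite{LPV,Ev}. The second term has served as a heuristic device. Indeed, (\ref{cell}) may have many solutions, they need not admit a continuous selection with respect to $c$ (see \cite{MTY}), and nothing in (\ref{cell}) fixes the additive constant.

What has been established is the size of $u^\e-\bu$. The bound $O(\e^{1/3})$ is due to I. Capuzzo-Dolcetta and H. Ishii \cite{CDI}. For convex $H$ independent of $u$, it was improved in \cite{MTY}, and H. V. Tran and Y. Yu \cite{TY} obtained the optimal bound $O(\e)$ from a lemma of D. Burago \cite{Bu}. See \cite{LTZ} for stationary equations depending on $u$. Corrector theorems are known in one space dimension \cite{ES}, and for viscous equations with well-prepared data \cite{KL}. To our knowledge, for first order equations in dimension $n\ge2$, neither the term of order $\e$ nor the oscillations of $\partial_xu^\e$ have been identified. This is the purpose of the present paper. We work under the following assumptions.
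\begin{itemize}
\item[\textbf{(H1)}] \textbf{Positive Definiteness}: the matrix $\partial_p^2H$ is everywhere positive definite.
\item[\textbf{(H2)}] \textbf{Superlinear Growth}: $H(X,0,p)/|p|\to\infty$ as $|p|\to\infty$, uniformly in $X$.
\item[\textbf{(H3)}] \textbf{Lipschitz Dependence}: $|H(X,u,p)-H(X,u',p)|\le\lambda\min\{|u-u'|,1\}$ for some $\lambda\geq0$.
\item[\textbf{(H4)}] \textbf{Initial Data}: $g$ is $C^1$ and Lipschitz on $\R^n$, and $\psi$ is Lipschitz on $\T^n$.
\end{itemize}
No monotonicity in $u$ is assumed. The truncation at $1$ in (H3) only serves to admit unbounded $g$. We consider the two couplings $\kappa=1$ and $\kappa=\e$. Each contains the classical case, in which $H$ does not depend on $u$.

For $\kappa=1$, the limit $\bu$ of $u^\e$ solves $\partial_t\bu+\bar H(\bu,\partial_x\bu)=0$ with $\bu(\cdot,0)=g$. Our first theorem says that (\ref{ansatz}) gives the correct local shape of $u^\e$.

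\begin{Theorem}\label{one}
Let $\kappa=1$ and $t>0$. Suppose that $\bu(\cdot,t)$ is differentiable at $x$, and put $r=\bu(x,t)$, $c=\partial_x\bu(x,t)$. Let $(x_\e,t_\e)\to(x,t)$ with $x_\e\in\e\Z^n$. Then every sequence $\e\to0$ has a subsequence along which
\[
\frac{u^\e(x_\e+\e X,t_\e+\e S)-u^\e(x_\e,t_\e)}{\e}\longrightarrow c\cdot X-\bar H(r,c)S+v(X),
\]
locally uniformly and in $W^{1,2}_{\rm loc}(\R^{n+1})$, where $v$ is a weak KAM solution of (\ref{cell}).
\end{Theorem}

For $\kappa=\e$ we can say which solution is selected, and with which constant. Some notation is needed. Let $L(X,u,q)$ be the Lagrangian of $H$, and put
\[
L_0=L(\cdot,0,\cdot),\qquad L_1=\partial_uL(\cdot,0,\cdot),\qquad\alpha=\bar H(0,\cdot).
\]
Let $\beta$ be the convex conjugate of $\alpha$. The limit of $u^\e$ is now
\begin{equation}\label{hopf}
\bu(x,t)=\min_{y\in\R^n}\Big\{g(y)+t\beta\Big(\frac{x-y}{t}\Big)\Big\}.
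\end{equation}
We call the minimizers in (\ref{hopf}) the \emph{feet} of $(x,t)$. They form a compact set $\Y(x,t)$, and for $y\in\Y(x,t)$ we write $c_y=Dg(y)$. For $c\in\R^n$, let $\MM_c$ be the set of Mather measures of $L_0$ in the class $c$, and let $\Phi_c$ be the Ma\~n\'e potential (see Section 2). The rotation vector of $\mu\in\MM_c$ is $\rho(\mu)=\int q\,d\mu$.

\begin{Definition}\label{itin}
Let $y\in\Y(x,t)$ and $c=c_y$. An \emph{itinerary} $I$ from $y$ to $(x,t)$ consists of times $0=s_0<\dots<s_m=t$, ergodic measures $\mu_1,\dots,\mu_m\in\MM_c$, and points $z_j$ in the projection of $\supp\mu_j$ to $\T^n$, subject to one condition: the polygon $\xi$ with $\xi(0)=y$ and $\dot\xi=\rho(\mu_j)$ on $(s_{j-1},s_j)$ satisfies $\xi(t)=x$. The \emph{cost} of $I$ at $X\in\T^n$ is
\begin{equation}\label{cost}
\begin{split}
C_I(X)={}&\min_{Z\in\T^n}\{\psi(Z)+\Phi_c(Z,z_1)\}+\sum_{j=1}^{m-1}\Phi_c(z_j,z_{j+1})+\Phi_c(z_m,X)\\
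&+\sum_{j=1}^m\int L_1\,d\mu_j\int_{s_{j-1}}^{s_j}\bu(\xi(s),s)\,ds .
\end{split}
\end{equation}
We set $v_y(X)=\inf_IC_I(X)$, the infimum being over all itineraries from $y$ to $(x,t)$.
\end{Definition}

The function $v_y$ depends on $(x,t)$ as well as on $y$. It is a weak KAM solution of (\ref{cell}) with $r=0$ and $c=c_y$. We say that \emph{the two-scale expansion holds at} $(x,t)$ if, as $\e\to0$,
\begin{equation}\label{exp}
u^\e(x+\e X,t+\e S)=\bu(x,t)+\e\inf_{y\in\Y(x,t)}\Big\{c_y\cdot X-\alpha(c_y)S+v_y\Big(\frac x\e+X\Big)\Big\}+o(\e),
\end{equation}
uniformly for $(X,S)$ in compact sets. The following is our main result.

\begin{Theorem}\label{two}
Let $\kappa=\e$. The two-scale expansion holds at every point of $\R^n\times(0,\infty)$ in each of the following cases:
\begin{itemize}
\item[(a)] $n\le2$, or $n=3$ and $H$ is $C^4$;
\item[(b)] $H$ is replaced by $H+V(X)$, where $V$ belongs to a residual subset of $C^\infty(\T^n)$ which depends only on $H$;
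\item[(c)] $g$ is convex.
\end{itemize}
Moreover, for every $n$ and every $H$:
\begin{itemize}
\item[(d)] if $Dg$ is locally Lipschitz, then for almost every $p\in\R^n$ the expansion for the datum $g(x)+p\cdot x$ holds at almost every $(x,t)$.
\end{itemize}
\end{Theorem}

At a shock of $\bu$, formula (\ref{exp}) gives the inner structure of the transition layer. At a point where $\bu(\cdot,t)$ is differentiable, all feet have $c_y=\partial_x\bu(x,t)$ and a single corrector appears. If $\alpha$ is differentiable too, we obtain (\ref{ansatz}) literally. Here $h_c$ denotes the Peierls barrier.

\begin{Theorem}\label{three}
Let $H$ be independent of $u$, and suppose that the two-scale expansion holds at $(x,t)$. If $\bu(\cdot,t)$ is differentiable at $x$ and $\alpha$ is differentiable at $c=\partial_x\bu(x,t)$, then
\[
u^\e(x,t)=\bu(x,t)+\e\,v(x/\e,c)+o(\e),\qquad v(X,c)=\min_{Z\in\T^n}\{\psi(Z)+h_c(Z,X)\}.
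\]
\end{Theorem}

Thus the selected corrector is the limit of the Lax-Oleinik semigroup of class $c$ started from $\psi$. As an application of Theorems \ref{one} and \ref{two}, we identify the Young measure of the gradient.

\begin{Theorem}\label{four}
Assume one of the following.
\begin{itemize}
\item[(i)] $\kappa=1$, and for almost every $(x,t)$ the cell problem with $(r,c)=(\bu,\partial_x\bu)(x,t)$ has only one solution $v(\cdot\,;x,t)$ up to constants.
\item[(ii)] $\kappa=\e$, the two-scale expansion holds almost everywhere, and $v(\cdot\,;x,t)=\inf_{y\in\Y(x,t)}v_y$.
\end{itemize}
Then for every $F\in C(\T^n\times\R^n)$ and $T>0$,
\[
F(x/\e,\partial_xu^\e)\rightharpoonup\int_{\T^n}F\big(X,\partial_x\bu(x,t)+\partial_Xv(X;x,t)\big)\,dX
\]
weakly-$*$ in $L^\infty(\R^n\times(0,T))$.
\end{Theorem}

The last result shows that (\ref{exp}) cannot be reduced to (\ref{ansatz}) in general, and that it has no analogue for $\kappa=1$.

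\begin{Theorem}\label{five}
{\rm I.} There are a smooth $H$ on $\T^2\times\R^2$, independent of $u$, and two smooth data whose homogenized solutions both vanish on an open set, while their correctors differ at every point of that set.

{\rm II.} There is a smooth $H$ with $n=1$, non-decreasing in $u$, such that for $\kappa=1$ and $g=\psi=0$ one has $(u^\e-\bu)/\e\to+\infty$ at every $(x,t)$ with $t>0$.
\end{Theorem}

We do not claim that the error in (\ref{exp}) is uniform in $(x,t)$. We also do not know whether, for $n\geq4$, the expansion holds at every point for every $H$ and $g$.

Two ingredients of the proof of Theorem \ref{two} come from earlier work. One is Fathi's convergence theorem. The other is the idea of cutting a long orbit into boundedly many pieces with a prescribed total displacement, due to Burago \cite{Bu} and brought into homogenization in \cite{TY}. There the pieces are rejoined at a bounded cost, which yields the bound $O(\e)$. We take the pieces inside one static class, where they can be rejoined at no cost. For the opposite inequality we vary the cohomology class with $\e$. The Ma\~n\'e potential is a priori only upper semicontinuous in the class, and cases (a)--(d) are four ways of overcoming this.

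Section 2 collects the tools. Theorem \ref{one} is proved in Section 3. Section 4 deals with the choice of the cohomology class, and Section 5 contains the proof of Theorem \ref{two}. The remaining theorems are derived in Section 6.

\section{\sc Preliminaries}

\subsection{The implicit variational principle}

Write $\phi^\e=g+\e\psi(\cdot/\e)$. The Lagrangian $L$ is $C^2$ and satisfies the same estimate (H3) as $H$. The fixed point argument of \cite[Section 3.1]{SWY} uses only this Lipschitz bound and Tonelli's existence theorem. It applies in the complete metric space $\phi^\e+C_b(\R^n\times[0,T])$, and it represents the viscosity solution of (\ref{hj}) as
\begin{equation}\label{vp}
u^\e(x,t)=\min_{\gamma(t)=x}\Big\{\phi^\e(\gamma(0))+\int_0^tL\big(\gamma(s)/\e,\kappa u^\e(\gamma(s),s),\dot\gamma(s)\big)\,ds\Big\},
\end{equation}
where $\gamma$ ranges over absolutely continuous curves. As in \cite[Sections 4 and 5.1]{SWY}, the maps $T_t:\phi^\e\mapsto u^\e(\cdot,t)$ form a semigroup, and every curve satisfies
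\begin{equation}\label{dom}
u^\e(\gamma(t_2),t_2)-u^\e(\gamma(t_1),t_1)\le\int_{t_1}^{t_2}L\big(\gamma/\e,\kappa u^\e(\gamma,s),\dot\gamma\big)\,ds,
\end{equation}
with equality along the minimizers of (\ref{vp}).

\begin{Lemma}\label{lip}
For each $T>0$ there is $R$, independent of $\e$ and $\kappa$, such that $u^\e$ is $R$-Lipschitz on $\R^n\times[0,T]$ and the minimizers of (\ref{vp}) with $t\le T$ satisfy $|\dot\gamma|\le R$ almost everywhere.
\end{Lemma}

\begin{proof}
The data $\phi^\e$ have a common Lipschitz constant $K$. We have $L\ge K|q|-C$ everywhere and $L\le C$ for $|q|\le1$. Hence $|u^\e(\cdot,s)-\phi^\e|\le Cs$ by (\ref{vp}). Gronwall's inequality and (\ref{vp}) give $\|T_t\phi-T_t\phi'\|_\infty\le e^{\lambda t}\|\phi-\phi'\|_\infty$, so that
\[
|u^\e(x,t+s)-u^\e(x,t)|\le Ce^{\lambda t}s.
\]
Applying (\ref{dom}) to segments of unit speed, we obtain the Lipschitz bound in $x$. Along a minimizer (\ref{dom}) is an equality, so $L\le C(1+|\dot\gamma|)$ almost everywhere. Superlinearity then bounds $|\dot\gamma|$.
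\end{proof}

For $\kappa=1$ and for $\kappa=0$, the locally uniform convergence $u^\e\to\bu$ is the homogenization theorem \cite{LPV,Ev}. By (\ref{vp}) and Lemma \ref{lip}, the solutions for $\kappa=\e$ and $\kappa=0$ differ by $O(\e)$ on compact sets. So both converge to (\ref{hopf}).

\subsection{The minimal action, the Peierls barrier and Mather measures}

The functions $\alpha$ and $\beta$ are Mather's functions for $L_0$. They are convex and superlinear. For a curve $\Gamma:[\tau_1,\tau_2]\to\T^n$, or a lift of it to $\R^n$, put
\[
A_c(\Gamma)=\int_{\tau_1}^{\tau_2}\big(L_0(\Gamma,\dot\Gamma)-c\cdot\dot\Gamma+\alpha(c)\big)\,d\tau.
\]
Let $h_{c,\tau}(Z,Z')$ be the minimum of $A_c$ over curves in $\T^n$ which go from $Z$ to $Z'$ in time $\tau$. The Ma\~n\'e potential, the Peierls barrier and the projected Aubry set are
\[
\Phi_c=\inf_{\tau>0}h_{c,\tau},\qquad h_c=\liminf_{\tau\to\infty}h_{c,\tau},\qquad\Au_c=\{z:h_c(z,z)=0\}.
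\]
A weak KAM solution of (\ref{cell}) with $r=0$ is a function with $v(X)=\min_Z\{v(Z)+h_{c,\tau}(Z,X)\}$ for all $\tau>0$. This is the same as a viscosity solution. We use the following standard facts (see \cite{CI,F,Man,Mat}).
\begin{itemize}
\item[(P1)] $\Phi_c$ vanishes on the diagonal and satisfies the triangle inequality. It is bounded and Lipschitz, locally uniformly in $c$.
\item[(P2)] (Fathi \cite{F98}) $h_{c,\tau}\to h_c$ uniformly as $\tau\to\infty$.
\item[(P3)] $h_c(Z,Z')=\min_{z\in\Au_c}\{\Phi_c(Z,z)+\Phi_c(z,Z')\}$. In particular $h_c=\Phi_c$ when one argument lies in $\Au_c$. For $z\in\Au_c$, $\Phi_c(z,\cdot)$ is a weak KAM solution. An infimum of weak KAM solutions, if finite, is again one.
\item[(P4)] Put $\delta_c(z,z')=\Phi_c(z,z')+\Phi_c(z',z)\geq0$. The relation $\delta_c=0$ divides $\Au_c$ into \emph{static classes}. The space of classes with the metric $\delta_c$ is the \emph{Mather quotient}.
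\item[(P5)] The measures in $\MM_c$ are invariant under the Euler-Lagrange flow of $L_0$, have a common compact support, and their ergodic components lie in $\MM_c$. We have $\partial\alpha(c)=\rho(\MM_c)$. The support of an ergodic $\mu\in\MM_c$ projects into one static class, and every static class carries such a measure. An orbit segment in $\supp\mu$ from $a$ to $b$ has $A_c=\Phi_c(a,b)$.
\item[(P6)] Let $c_k\to c$, and let $\Gamma_k$ be curves of duration $T_k\to\infty$ with $\sup_kA_{c_k}(\Gamma_k)<\infty$. Along a subsequence, the normalized occupation measures of $(\Gamma_k,\dot\Gamma_k)$ converge weakly to a measure in $\MM_c$.
\end{itemize}
The same statements hold for $L(\cdot,r,\cdot)$ with any fixed $r$. By (P1) and (P4), if $a$ is in the static class of $z$ and $b$ is in that of $z'$, then for every $Z$
\begin{equation}\label{add}
\Phi_c(a,Z)=-\Phi_c(z,a)+\Phi_c(z,Z),\qquad\Phi_c(Z,b)=\Phi_c(Z,z')+\Phi_c(z',b).
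\end{equation}

\begin{Lemma}\label{cara}
For $\nu\in\MM_c$ there are finitely many ergodic $\mu_i\in\MM_c$ with $\supp\mu_i\subset\supp\nu$, and weights $\theta_i>0$ of sum $1$, such that
\[
\sum_i\theta_i\rho(\mu_i)=\rho(\nu),\qquad\sum_i\theta_i\int L_1\,d\mu_i=\int L_1\,d\nu.
\]
\end{Lemma}

\begin{proof}
Almost every ergodic component $\mu$ of $\nu$ belongs to $\MM_c$ and is supported in $\supp\nu$. Apply to the vector $(\rho(\mu),\int L_1d\mu)$ the fact that the mean of a bounded random vector in $\R^{n+1}$ lies in the convex hull of any set which contains it almost surely.
\end{proof}

\section{\sc Microscopic profiles}

The functions $u^\e$ are in general not uniformly semiconcave. Along the lattice $\e\Z^n$, however, they admit uniform supergradients.

\begin{Lemma}\label{lattice}
Let $\kappa=1$ and let $K\subset\R^n\times[0,\infty)$ be compact. There are a constant $C$ and a modulus of continuity $\sigma$ with the following property. For each $\e$ and $(x,t)\in K$ there is $p$ with $|p|\le C$ such that
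\[
u^\e(x+k,t)\le u^\e(x,t)+p\cdot k+|k|\sigma(|k|)\qquad\text{for all }k\in\e\Z^n,\ |k|\le1.
\]
\end{Lemma}

\begin{proof}
Let $\gamma$ be a minimizer for $(x,t)$, and put
\[
z(s)=u^\e(\gamma(s),s),\qquad d(s)=u^\e(\gamma(s)+k,s)-z(s).
\]
By Lemma \ref{lip}, $|d|\le R|k|$ and $(\gamma,z,\dot\gamma)$ stays in a fixed compact set. We apply (\ref{dom}) to $\gamma+k$ and its equality case to $\gamma$. Since $k/\e\in\Z^n$, we get almost everywhere
\[
\dot d\le L(\gamma/\e,z+d,\dot\gamma)-L(\gamma/\e,z,\dot\gamma)\le b(s)d+C|k|^2,\qquad b=\partial_uL(\gamma/\e,z,\dot\gamma).
\]
Here $|b|\le\lambda$, and $b$ does not depend on $k$. Also $d(0)=g(\gamma(0)+k)-g(\gamma(0))$, because $\psi$ is periodic. Gronwall's inequality and the local uniform continuity of $Dg$ give the assertion with $p=e^{\int_0^tb}\,Dg(\gamma(0))$.
\end{proof}

\begin{Lemma}\label{strong}
Let $U_\e$ be locally equi-Lipschitz solutions of
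\[
\partial_SU_\e+H(X,r_\e(X,S),\partial_XU_\e)=0.
\]
Suppose that $r_\e\to r$ and $U_\e\to U$ locally uniformly, where $r$ is a constant. Then $U_\e\to U$ in $W^{1,2}_{\rm loc}$.
\end{Lemma}

\begin{proof}
By stability, $U$ is a viscosity solution of $\partial_SU+H(X,r,\partial_XU)=0$. All the equations hold almost everywhere. The derivatives of $U_\e$ converge weakly, so on any cube $Q$
\[
\int_Q\big[H(X,r,\partial_XU_\e)-H(X,r,\partial_XU)-\partial_pH(X,r,\partial_XU)\cdot\partial_X(U_\e-U)\big]\to0.
\]
By (H1) the integrand is at least a positive constant times $|\partial_X(U_\e-U)|^2$. The convergence of $\partial_SU_\e$ then follows from the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
Let $U_\e(X,S)$ be the quotient in the statement. By Lemma \ref{lip}, a subsequence converges locally uniformly to a Lipschitz function $U$ on $\R^{n+1}$. Since $x_\e\in\e\Z^n$, Lemma \ref{strong} applies. So the convergence holds in $W^{1,2}_{\rm loc}$, and $U$ solves $\partial_SU+H(X,r,\partial_XU)=0$.

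Fix $(X,S)$, and let $p_\e$ be given by Lemma \ref{lattice} at the point $(x_\e+\e X,t_\e+\e S)$. Every $k$ with $|k|<1$ is a limit of points of $\e\Z^n$. Hence every limit point $p$ of $p_\e$ satisfies
\[
\bu(x+k,t)\le\bu(x,t)+p\cdot k+|k|\sigma(|k|),
\]
which forces $p=c$. Now take $k=\e j$ in Lemma \ref{lattice}, with $j\in\Z^n$ fixed. In the limit,
\[
U(X+j,S)\le U(X,S)+c\cdot j.
\]
This holds for all $X$ and $j$, so it is an equality. Therefore
\[
W(X,S)=U(X,S)-c\cdot X+\bar H(r,c)S
\]
is periodic in $X$ and solves $\partial_SW+H(X,r,c+\partial_XW)=\bar H(r,c)$ for all $S\in\R$. With $h_{c,\tau}$ taken for $L(\cdot,r,\cdot)$, the Lax-Oleinik formula gives
\[
W(X,S)=\min_Z\{W(Z,-\tau)+h_{c,S+\tau}(Z,X)\}\qquad\text{for }\tau>-S.
\]
Thus $|W(X,S)-W(X,S')|\le\|h_{c,S+\tau}-h_{c,S'+\tau}\|_\infty$, which tends to $0$ as $\tau\to\infty$ by (P2). So $W$ does not depend on $S$, and it is a weak KAM solution of (\ref{cell}).
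\end{proof}

\section{\sc Choice of the cohomology class}

In this section and the next, $\kappa=\e$. For a fixed $(x,t)$ with $t>0$ we write
\[
\omega_y=\frac{x-y}t,\qquad J(y)=g(y)+t\beta(\omega_y),\qquad\ell(y,c)=g(y)+c\cdot(x-y)-t\alpha(c).
\]
Then $\ell(y,c)\le J(y)$, with equality exactly when $\omega_y\in\partial\alpha(c)$, that is, $c\in\partial\beta(\omega_y)$. A foot minimizes $J$, and $g$ is differentiable. Hence
\begin{equation}\label{foot}
\omega_y\in\partial\alpha(c_y),\qquad\ell(y,c_y)=\bu(x,t)\qquad\text{for }y\in\Y(x,t).
\end{equation}

\begin{Definition}\label{reg}
The point $(x,t)$ is \emph{regular} if the following holds. Whenever $\e_k\to0$, $y_k\to y\in\Y(x,t)$ and $J(y_k)\le\bu(x,t)+O(\e_k)$, there are classes $c_k\to c_y$ such that
\[
\Phi_{c_k}\to\Phi_{c_y}\ \text{uniformly},\qquad\ell(y_k,c_k)\ge\bu(x,t)-o(\e_k).
\]
\end{Definition}

The aim of this section is the next proposition.

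\begin{Proposition}\label{regular}
In cases (a), (b) and (c) of Theorem \ref{two}, every point is regular. In case (d), for almost every $p$, almost every point is regular.
\end{Proposition}

\subsection{Tilting the class}

\begin{Lemma}\label{tilt}
Let $y\in\Y(x,t)$ and $y'\in\R^n$. Let $\eta$ be the sum of $|y'-y|$ and the maximum of $|Dg-c_y|$ on the closed ball $B$ with center $y$ and radius $2|y'-y|$. Then there are $c^*$ and $\omega^*\in\partial\alpha(c^*)$ such that
\[
|c^*-c_y|\le\eta,\qquad|\omega^*-\omega_y|\le2|y'-y|/t,\qquad\ell(y',c^*)\ge\bu(x,t).
\]
\end{Lemma}

\begin{proof}
If $y'=y$, use (\ref{foot}). Otherwise $\eta>0$. Put $c=c_y$, $\omega'=\omega_{y'}$, and let $\omega^*$ minimize
\[
\omega\mapsto\beta(\omega)-c\cdot\omega+\eta|\omega-\omega'|.
\]
By (\ref{foot}), $\beta(\omega)-c\cdot\omega$ is minimal at $\omega_y$. Hence $|\omega^*-\omega'|\le|\omega_y-\omega'|$. This gives the bound on $\omega^*$ and shows that $y^*=x-t\omega^*$ lies in $B$. The optimality condition provides $c^*\in\partial\beta(\omega^*)$ with
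\[
|c^*-c|\le\eta,\qquad(c^*-c)\cdot(\omega'-\omega^*)=\eta|\omega'-\omega^*|.
\]
Since $y^*-y'=t(\omega'-\omega^*)$, we have
\[
g(y^*)\le g(y')+c\cdot(y^*-y')+\eta|y^*-y'|=g(y')+tc^*\cdot(\omega'-\omega^*).
\]
Adding $t\beta(\omega^*)=tc^*\cdot\omega^*-t\alpha(c^*)$, we get $\bu(x,t)\le J(y^*)\le\ell(y',c^*)$.
\end{proof}

\subsection{Continuity of the Ma\~n\'e potential}

For each $(Z,Z')$, the function $c\mapsto\Phi_c(Z,Z')$ is an infimum of continuous functions, so it is upper semicontinuous. The next lemma gives continuity. Its mechanism, a critical value argument on the Aubry set, is that of \cite{FFR} and \cite{Be}.

\begin{Lemma}\label{cont}
If the Mather quotient of the class $c$ has zero one-dimensional Hausdorff measure, then $\Phi_{c_k}\to\Phi_c$ uniformly whenever $c_k\to c$.
\end{Lemma}

\begin{proof}
By (P1) we may assume that $\Phi_{c_k}$ converges uniformly to some $\Phi_*$. Then $\Phi_*\le\Phi_c$, and $\Phi_*$ satisfies the triangle inequality. Fix $a\in\T^n$ and put
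\[
w=\Phi_*(a,\cdot),\qquad w_0=\Phi_c(a,\cdot),\qquad f=w-w_0.
\]
The increments of $w$ and $w_0$ from $Z$ to $Z'$ are at most $\Phi_c(Z,Z')$. Therefore $|f(Z)-f(Z')|\le\delta_c(Z,Z')$, and the compact set $f(\Au_c)$ has measure zero.

We have $f(a)=0$. Suppose that $f(b)<0$ for some $b$. Choose $r_1<r_2$ with $[r_1,r_2]\subset(f(b),0)\setminus f(\Au_c)$. Take curves from $a$ to $b$ whose action $A_{c_k}$ is at most $\Phi_{c_k}(a,b)+1/k$. The $k$-th curve contains an arc $\Gamma_k$ in $f^{-1}([r_1,r_2])$ which goes from a point $a_k$ with $f(a_k)=r_2$ to a point $b_k$ with $f(b_k)=r_1$. The rest of the curve has action at least $\Phi_{c_k}(a,a_k)+\Phi_{c_k}(a,b)-\Phi_{c_k}(a,b_k)$. Hence
\[
A_{c_k}(\Gamma_k)\le w(b_k)-w(a_k)+o(1).
\]
The durations of the $\Gamma_k$ are bounded. Otherwise (P6) would give a measure in $\MM_c$ supported over $f^{-1}([r_1,r_2])$, which is disjoint from $\Au_c$. By superlinearity their lengths are bounded too, so $A_c(\Gamma_k)=A_{c_k}(\Gamma_k)+o(1)$. It follows that
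\[
w_0(b_k)-w_0(a_k)\le A_c(\Gamma_k)\le w(b_k)-w(a_k)+o(1).
\]
This means $r_1-r_2\ge o(1)$, a contradiction. So $\Phi_*=\Phi_c$.
\end{proof}

\subsection{Proof of Proposition \ref{regular}}

\emph{Cases (a) and (b).} We use two published theorems on Tonelli Hamiltonians on closed manifolds.
\begin{itemize}
\item Fathi, Figalli and Rifford \cite{FFR}: the Mather quotient has zero one-dimensional Hausdorff measure if the dimension is at most $2$ and the Hamiltonian is $C^2$, or if the dimension is $3$ and the Hamiltonian is $C^{3,1}$.
\item Bernard and Contreras \cite{BC}: after adding a potential from a residual subset of $C^\infty$, every cohomology class has at most $1+b_1$ ergodic Mather measures, where $b_1$ is the first Betti number.
\end{itemize}
In the second situation the Mather quotients are finite, by (P5). So Lemma \ref{cont} applies to every class in both cases. Let $c_k$ be the class $c^*$ given by Lemma \ref{tilt} for $y'=y_k$. Since $g$ is $C^1$, we have $c_k\to c_y$, as required.

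\medskip
\emph{Case (c).} Take $c_k=c_y$. By convexity and (\ref{foot}), $\ell(y_k,c_y)\ge\ell(y,c_y)=\bu(x,t)$.

\medskip
\emph{Case (d).} We use Minty's parametrization of the graph of $\partial\alpha$. Each $\zeta\in\R^n$ is uniquely of the form $\zeta=c(\zeta)+\omega(\zeta)$ with $\omega(\zeta)\in\partial\alpha(c(\zeta))$, and the maps $c(\cdot)$, $\omega(\cdot)$ are $1$-Lipschitz. The map $\zeta\mapsto\Phi_{c(\zeta)}$, with values in the separable space $C(\T^n\times\T^n)$, is Borel. By the theorems of Lusin and Lebesgue there is a null set $N\subset\R^n$ such that each $\zeta\notin N$ is a density point of a compact set $K_\zeta\ni\zeta$ on which this map is continuous.

Let $J_p$ and $\bu_p$ correspond to the datum $g_p(x)=g(x)+p\cdot x$.

\medskip
\noindent\textbf{Claim.} For almost every $(p,x,t)$, each foot $y$ for the datum $g_p$ satisfies
\begin{itemize}
\item[(i)] $Dg_p(y)+\omega_y\notin N$;
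\item[(ii)] $J_p(y')\ge\bu_p(x,t)+\theta|y'-y|^2$ for some $\theta>0$ and all $y'$ near $y$.
\end{itemize}

By (\ref{foot}), the triples for which (i) fails lie in the image of the null set $N\times\R^n\times(0,\infty)$ under
\[
(\zeta,y,t)\mapsto\big(c(\zeta)-Dg(y),\ y+t\omega(\zeta),\ t\big).
\]
This is a locally Lipschitz map between open subsets of $\R^{2n+1}$, so the image is null.

For (ii), note that $p\mapsto\bu_p(x,t)$ is finite and concave. By the theorems of Alexandrov and Fubini, for almost every $(p,x,t)$ there is $M>0$ such that
\[
\bu_{p+p'}+\bu_{p-p'}-2\bu_p\ge-M|p'|^2\qquad\text{for small }p',
\]
all functions being evaluated at $(x,t)$. If $y$ is a foot for $g_p$, then $\bu_{p-p'}\le\bu_p-p'\cdot y$. Therefore
\[
J_p(y')\ge\bu_{p+p'}-p'\cdot y'\ge\bu_p-p'\cdot(y'-y)-M|p'|^2.
\]
The choice $p'=-(y'-y)/(2M)$ gives (ii), and the claim is proved.

\medskip
Fix a triple as in the claim and drop the index $p$. Let $\e_k,y_k,y$ be as in Definition \ref{reg}, and put $\zeta=c_y+\omega_y$. By (ii), $|y_k-y|=O(\sqrt{\e_k})$. Since $Dg$ is locally Lipschitz, Lemma \ref{tilt} gives points $\zeta_k^*=c_k^*+\omega_k^*$ with
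\[
|\zeta_k^*-\zeta|=O(\sqrt{\e_k}),\qquad\ell(y_k,c_k^*)\ge\bu(x,t).
\]
As $\zeta$ is a density point of $K_\zeta$, there are $\zeta_k\in K_\zeta$ with $|\zeta_k-\zeta_k^*|=o(\sqrt{\e_k})$. Put $c_k=c(\zeta_k)$. Then $c_k\to c_y$ and $\Phi_{c_k}\to\Phi_{c_y}$. Because $\omega(\zeta_k)\in\partial\alpha(c_k)$,
\[
\ell(y_k,c_k)-\ell(y_k,c_k^*)\ge t\,(c_k-c_k^*)\cdot\big(\omega_{y_k}-\omega(\zeta_k)\big).
\]
The first factor is $o(\sqrt{\e_k})$ and the second is $O(\sqrt{\e_k})$. Hence $(x,t)$ is regular. \qed

\section{\sc The two-scale expansion}

By Proposition \ref{regular}, Theorem \ref{two} follows once we prove that (\ref{exp}) holds at every regular point. Fix $(x,t)$ with $t>0$.

Itineraries exist from every foot. Indeed, by (\ref{foot}) and (P5), $\omega_y=\rho(\nu)$ for some $\nu\in\MM_{c_y}$, and Lemma \ref{cara} decomposes $\nu$. By (P1) the costs (\ref{cost}) are bounded below, uniformly in $y$ and $I$. By (P3) each $v_y$ is a weak KAM solution, and by (P1) these functions are equi-Lipschitz.

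It is therefore enough to consider sequences $\e\to0$ and $(X_\e,S_\e)\to(X,S)$ along which $P_\e=x/\e+X_\e$ converges modulo $\Z^n$ to some $P\in\T^n$. We must show that
\[
w_\e:=\frac{u^\e(x+\e X_\e,t+\e S_\e)-\bu(x,t)}\e\longrightarrow w^*:=\inf_{y\in\Y(x,t)}\{c_y\cdot X-\alpha(c_y)S+v_y(P)\}.
\]

\subsection{Step 1: the action in microscopic variables}

Put $T_\e=t/\e+S_\e$. For $\Gamma:[0,T_\e]\to\R^n$ with $\Gamma(T_\e)=P_\e$, let
\[
\mathcal J(\Gamma)=\frac{\phi^\e(\e\Gamma(0))-\bu(x,t)}\e+\int_0^{T_\e}L\big(\Gamma,\e u^\e(\e\Gamma,\e\tau),\dot\Gamma\big)\,d\tau.
\]
By (\ref{vp}), $w_\e=\min\mathcal J$. For every $c\in\R^n$, the definitions of $A_c$ and $\ell$ give the identity
\begin{equation}\label{id}
\mathcal J(\Gamma)=\frac{\ell(\e\Gamma(0),c)-\bu(x,t)}\e+c\cdot X_\e-\alpha(c)S_\e+\psi(\Gamma(0))+A_c(\Gamma)+E(\Gamma),
\end{equation}
where
\[
E(\Gamma)=\int_0^{T_\e}\big[L(\Gamma,\e u^\e(\e\Gamma,\e\tau),\dot\Gamma)-L_0(\Gamma,\dot\Gamma)\big]d\tau.
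\]
Suppose that $|\dot\Gamma|$ is bounded independently of $\e$. Then $\e\Gamma$ stays in a compact set. Taylor's formula and the convergence $u^\e\to\bu$ show that
\begin{equation}\label{E}
E(\Gamma)=\e\int_0^{T_\e}\bu(\e\Gamma,\e\tau)\,L_1(\Gamma,\dot\Gamma)\,d\tau+o(1).
\end{equation}
In particular $E(\Gamma)$ is bounded.

\subsection{Step 2: orbit segments with prescribed averages}

Birkhoff's theorem controls the displacement along one orbit only up to $o(T)$. Boundedly many segments do much better. We use the theorem of Hobby and Rice \cite{HR}: given $d$ integrable functions on an interval, one can cut the interval at $d$ points at most and divide the pieces into two families, each carrying half of the integral of every function. The iteration below follows \cite{SW}.

\begin{Lemma}\label{pieces}
Let $\mu\in\MM_c$ be ergodic, let $f=(q,L_1)$, and let $T>0$. There are $n+2$ orbit segments $\Gamma_i$ in $\supp\mu$, some possibly reduced to points, whose durations add up to $T$ and such that
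\[
\Big|\sum_i\int f(\Gamma_i,\dot\Gamma_i)\,d\tau-T\int f\,d\mu\Big|\le1.
\]
\end{Lemma}

\begin{proof}
By Birkhoff's theorem there are an orbit $\Gamma$ in $\supp\mu$ and an integer $j\geq0$ with
\[
\Big|2^{-j}\int_0^{2^jT}f(\Gamma,\dot\Gamma)\,d\tau-T\int f\,d\mu\Big|\le1.
\]
Consider the $d=n+2$ functions of $\tau$ given by $1$ and the components of $f(\Gamma,\dot\Gamma)$. Take any union of at most $d$ intervals, lay the intervals end to end, and apply the Hobby-Rice theorem. This produces at most $2d$ intervals, divided into two families. One family has at most $d$ members, and it carries half of each integral. Starting from $[0,2^jT]$, we repeat this operation $j$ times.
\end{proof}

\subsection{Step 3: the upper bound}

\begin{Lemma}\label{upper}
At every point $(x,t)$, $\limsup w_\e\le w^*$.
\end{Lemma}

\begin{proof}
Fix a foot $y$, an itinerary $I$ from $y$, and $\delta>0$. Put $c=c_y$. Repeating a pair $(\mu_j,z_j)$ on consecutive time intervals does not change the cost. So we may assume $s_j-s_{j-1}\le\delta$ for all $j$. Let $Z$ attain the minimum in (\ref{cost}), and let $k=m(n+2)+1$. By (P2), fix $\tau_0$ with $\|h_{c,\tau_0}-h_c\|_\infty\le\delta/k$. None of these choices depends on $\e$.

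For small $\e$, apply Lemma \ref{pieces} to each $\mu_j$ with the duration
\[
T_j=\frac{s_j-s_{j-1}}\e\quad(j<m),\qquad T_m=\frac{s_m-s_{m-1}}\e+S_\e-k\tau_0.
\]
This gives $k-1$ orbit segments, which we list in the order of $j$. We join $Z$ to the first segment, each segment to the next, and the last segment to $P_\e$. For this we use $k$ minimizers of $h_{c,\tau_0}$, which we call connectors. The resulting curve on $\T^n$ has duration exactly $T_\e$. Let $\Gamma$ be its lift with $\Gamma(T_\e)=P_\e$. Its speed is bounded independently of $\e$. We estimate the terms of (\ref{id}).

By (P5), a segment from $a$ to $b$ has action $\Phi_c(a,b)$. A connector from $a$ to $b$ has at least one end in $\Au_c$, so by (P3) its action is at most $\Phi_c(a,b)+\delta/k$. The ends of the segments taken from $\mu_j$ lie in the static class of $z_j$. By (\ref{add}) the sum telescopes:
\[
A_c(\Gamma)\le\Phi_c(Z,z_1)+\sum_{j<m}\Phi_c(z_j,z_{j+1})+\Phi_c(z_m,P_\e)+\delta.
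\]

The connectors have bounded total displacement. By Lemma \ref{pieces}, the segments taken from $\mu_j$ have total displacement $(s_j-s_{j-1})\rho(\mu_j)/\e+O(1)$. Consequently
\[
\e\Gamma(0)=y+O(\e),\qquad\e\Gamma(s_j/\e)=\xi(s_j)+O(\e)\quad(j<m).
\]
Since $Dg(y)=c$, (\ref{foot}) gives
\[
\ell(\e\Gamma(0),c)-\bu(x,t)=g(\e\Gamma(0))-g(y)-c\cdot(\e\Gamma(0)-y)=o(\e).
\]

Along the segments taken from $\mu_j$, the point $(\e\Gamma,\e\tau)$ stays within $C\delta+O(\e)$ of $(\xi(s_j),s_j)$. Here $C$ depends only on the bound for the velocities in the supports of $\MM_c$. The connectors contribute $O(\e)$ to the integral in (\ref{E}). So by Lemma \ref{pieces}, $E(\Gamma)$ differs from the last sum in (\ref{cost}) by at most $C'\delta+o(1)$, with $C'$ independent of $\delta$.

Finally $\psi(\Gamma(0))=\psi(Z)$. Inserting these estimates in (\ref{id}), we obtain
\[
\limsup w_\e\le c\cdot X-\alpha(c)S+C_I(P)+(C'+1)\delta.
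\]
Let $\delta\to0$ and take the infimum over $I$ and $y$.
\end{proof}

\subsection{Step 4: the lower bound}

\begin{Lemma}\label{lower}
If $(x,t)$ is regular, then $\liminf w_\e\ge w^*$.
\end{Lemma}

\begin{proof}
We pass to a subsequence realizing the lower limit, and later to further subsequences without comment. Let $\Gamma_\e$ minimize $\mathcal J$ and put $y_\e=\e\Gamma_\e(0)$. By Lemma \ref{lip}, $|\dot\Gamma_\e|\le R$. So $y_\e\to y$ for some $y$, and the curves $s\mapsto\e\Gamma_\e(s/\e)$ converge to an $R$-Lipschitz curve $\gamma$ with $\gamma(0)=y$ and $\gamma(t)=x$. By Lemma \ref{upper}, $w_\e$ is bounded above.

First use (\ref{id}) with a class in $\partial\beta(\omega_{y_\e})$. These classes are bounded, so $A_c(\Gamma_\e)$ is bounded below by (P1). It follows that $J(y_\e)\le\bu(x,t)+O(\e)$. In particular $y$ is a foot. Put $c=c_y$, and let $c_\e\to c$ be given by Definition \ref{reg}. Using (\ref{id}) with $c_\e$, we get
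\begin{equation}\label{low}
w_\e\ge c\cdot X-\alpha(c)S+\psi(\Gamma_\e(0))+A_{c_\e}(\Gamma_\e)+E(\Gamma_\e)-o(1).
\end{equation}
Hence $A_{c_\e}(\Gamma_\e)$ is bounded above. By (P1) the same is true on every subinterval.

We now read off an itinerary from $\Gamma_\e$. Fix an integer $M\geq1$ and put $t_j=jt/M$. Divide $[0,T_\e]$ at the times $t_j/\e$, $0<j<M$. By (P6), the occupation measure of $\Gamma_\e$ on the $j$-th interval converges to some $\nu_j\in\MM_c$, supported in $\{|q|\le R\}$. Integrating $q$, and using (\ref{E}), we find
\begin{equation}\label{nu}
\gamma(t_j)-\gamma(t_{j-1})=\frac tM\rho(\nu_j),\qquad
\Big|E(\Gamma_\e)-\frac tM\sum_j\bu(\gamma(t_j),t_j)\int L_1\,d\nu_j\Big|\le\frac CM+o(1),
\end{equation}
with $C$ independent of $M$.

Let $\mu_{ji}$ and $\theta_{ji}$ be given by Lemma \ref{cara} for $\nu_j$, and choose $z_{ji}$ in the projection of $\supp\mu_{ji}$. Since $\supp\mu_{ji}\subset\supp\nu_j$, there are times $\tau^\e_{ji}$ in the $j$-th interval such that $\Gamma_\e(\tau_{ji}^\e)\to z_{ji}$ modulo $\Z^n$. We may assume that the order of these times does not depend on $\e$, and we number the indices $i$ in this order.

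Let $I$ use the pairs $(\mu_{ji},z_{ji})$ in lexicographic order, with durations $\theta_{ji}t/M$. By (\ref{nu}) its polygon $\xi$ agrees with $\gamma$ at the times $t_j$. So $I$ is an itinerary from $y$ to $(x,t)$. Since $|\dot\xi|\le R$, Lemma \ref{cara} and (\ref{nu}) show that $E(\Gamma_\e)$ differs from the last sum in (\ref{cost}) by at most $C/M+o(1)$, after enlarging $C$.

Denote the points $z_{ji}$, in order, by $z_1,\dots,z_m$. Cut $\Gamma_\e$ at the times $\tau_{ji}^\e$ and bound the action of each piece from below by $\Phi_{c_\e}$. Since $\Phi_{c_\e}\to\Phi_c$ uniformly,
\[
A_{c_\e}(\Gamma_\e)\ge\Phi_c(\Gamma_\e(0),z_1)+\sum_{j<m}\Phi_c(z_j,z_{j+1})+\Phi_c(z_m,P)-o(1).
\]
Inserting these estimates in (\ref{low}), we obtain
\[
\liminf w_\e\ge c\cdot X-\alpha(c)S+C_I(P)-\frac CM\ge w^*-\frac CM.
\]
As $M$ is arbitrary, the lemma follows.
\end{proof}

Lemmas \ref{upper} and \ref{lower}, together with Proposition \ref{regular}, prove Theorem \ref{two}.

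\section{\sc Consequences and examples}

Let $\bu$ be given by (\ref{hopf}) and let $y\in\Y(x,t)$. Then $\bu(x+k,t)\le g(y+k)+t\beta(\omega_y)$ for all $k$, with equality at $k=0$. Hence $c_y=\partial_x\bu(x,t)$ whenever this derivative exists.

\subsection{Proof of Theorem \ref{three}}

Here $L_1=0$, and every foot $y$ has $c_y=c$. By (\ref{foot}) and (P5), every ergodic $\mu\in\MM_c$ has $\rho(\mu)=D\alpha(c)=\omega_y$. So every such $\mu$ defines an itinerary with $m=1$. By the triangle inequality, longer itineraries are not cheaper. Every static class carries such a measure, so (\ref{add}) and (P3) give
\[
v_y(X)=\min_Z\min_{z\in\Au_c}\{\psi(Z)+\Phi_c(Z,z)+\Phi_c(z,X)\}=\min_Z\{\psi(Z)+h_c(Z,X)\}.
\]
It remains to take $X=0$ and $S=0$ in (\ref{exp}). \qed

\subsection{Proof of Theorem \ref{four}}

Divide space-time into cells $(x_\e,t_\e)+\e[0,1)^{n+1}$ with $(x_\e,t_\e)\in\e\Z^{n+1}$. Let $F_\e$ be the function which equals, on each cell, the mean of $F(x/\e,\partial_xu^\e)$ over that cell. By Lemma \ref{lip} both functions are uniformly bounded for $t\le T$. Their difference tends to zero weakly-$*$.

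Fix $(x,t)$ outside a null set, and let $(x_\e,t_\e)$ be the corner of its cell. Up to additive constants, $u^\e(x_\e+\e X,t_\e+\e S)/\e$ converges locally uniformly to
\[
\partial_x\bu(x,t)\cdot X-\bar H\big(r,\partial_x\bu(x,t)\big)S+v(X;x,t).
\]
In case (i) this follows from Theorem \ref{one} and uniqueness, with $r=\bu(x,t)$. In case (ii) it follows from (\ref{exp}), with $r=0$. By Lemma \ref{strong} the gradients converge in $L^2([0,1]^{n+1})$. Hence $F_\e(x,t)$ converges to the stated integral, and dominated convergence concludes the proof. \qed

\subsection{Proof of Theorem \ref{five}}

\emph{Part I.} Let $\psi=0$ and
\[
H(X,p)=\tfrac12|p|^2+p_1\cos2\pi X_2-\sin^22\pi X_2,
\]
so that
\[
L_0(X,q)=\tfrac12(q_1-\cos2\pi X_2)^2+\tfrac12q_2^2+\sin^22\pi X_2.
\]
This Lagrangian is nonnegative. It vanishes exactly on two closed orbits, which lie in $\{X_2=0\}$ and $\{X_2=\frac12\}$ and have rotation vectors $(1,0)$ and $(-1,0)$. Thus $\alpha(0)=0$, $\beta\ge0$, and $\{\beta=0\}=[-1,1]\times\{0\}$. The two orbits carry the ergodic measures of $\MM_0$. For points $z_+$ and $z_-$ on them,
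\[
\Phi_0(z_+,z_-)=\Phi_0(z_-,z_+)=\int_0^{1/2}\sqrt2\sin2\pi s\,ds=\frac{\sqrt2}\pi.
\]
Also $\min_Z\Phi_0(Z,z_\pm)=0$.

For $g=0$ we have $\bu=0$, and either orbit alone is an itinerary from a suitable foot. The corrector is therefore $\min_\pm\Phi_0(z_\pm,\cdot)$.

For $g(x)=\sqrt{1+x_1^2}-1$ we again have $\bu=0$ on the open set $\{|x_1|<t\}$. There the only foot is $y=(0,x_2)$, with $c_y=0$ and $\omega_y=(x_1/t,0)$. Every itinerary must now use both orbits. The corrector is therefore $\sqrt2/\pi+\min_\pm\Phi_0(z_\pm,\cdot)$. Theorem \ref{two}(a) applies to both data.

\medskip
\emph{Part II.} Let $a(u)=2+\arctan u$. Choose $\theta\in C_c^\infty(\R)$ with $|\theta'|\le a'$ which changes sign infinitely often in every interval $(-\delta,0)$. Put
\[
H(X,u,p)=\tfrac12p^2-\sin^22\pi X+a(u)+\theta(u)\cos2\pi X.
\]
Then (H1)--(H3) hold and $\partial_uH\ge0$. Moreover,
\[
\bar H(r,0)=\max_XH(X,r,0)=a(r)+|\theta(r)|=:b(r),
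\]
and $b$ lies between two positive constants. Let $G'=1/b$ with $G(0)=0$. The limit $\bu$ depends only on $t$ and satisfies $G(\bu(t))=-t$.

Let $\gamma$ be a minimizer for $(x,t)$, and put $z(s)=u^\e(\gamma(s),s)$. Since $\dot z=L(\gamma/\e,z,\dot\gamma)$,
\[
G(u^\e(x,t))-G(\bu(t))=\int_0^t\frac{D(s)}{b(z(s))}\,ds,
\]
where
\[
D=\tfrac12\dot\gamma^2+\sin^2\frac{2\pi\gamma}\e+|\theta(z)|-\theta(z)\cos\frac{2\pi\gamma}\e\ge0.
\]
So $u^\e(x,t)-\bu(t)$ is comparable to $\int_0^tD\,ds$, and both tend to $0$.

Given $k$, choose $k+1$ disjoint closed intervals in $(0,t)$ on which $\theta(\bu)$ does not vanish and has alternating signs. We have $z\to\bu$ uniformly and $\int_0^tD\,ds\to0$. Hence, for small $\e$, each of these intervals contains a time at which $\cos(2\pi\gamma/\e)$ has the sign of $\theta(\bu)$ and absolute value at least $\frac12$. Between two consecutive such times,
\[
\int D\,ds\ge\sqrt2\int\Big|\sin\frac{2\pi\gamma}\e\Big|\,|\dot\gamma|\,ds\ge\frac{\sqrt2}{2\pi}\,\e.
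\]
Thus $\liminf(u^\e-\bu)/\e$ is at least a fixed positive multiple of $k$. Since $k$ is arbitrary, the limit is $+\infty$. \qed

\end{document}
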